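\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\tM}{\widetilde M}
\newcommand{\tK}{\widetilde K}
\newcommand{\dinf}{\delta_\Gamma^\infty}
\newcommand{\less}{\lambda_{\mathrm{ess}}}
\newcommand{\calK}{\mathcal K}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\bbH}{\mathbb H}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Isom}{Isom}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{coro}[theo]{Corollary}

\title{Entropy at infinity and finiteness theorems in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
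\maketitle

\begin{abstract}
We show that finiteness properties of the fundamental group of a negatively curved manifold force two gaps in the possible values of its entropy at infinity.

If the curvature is pinched and at most $-1$, and the fundamental group is finitely generated, then either the manifold is geometrically finite or its entropy at infinity is at least $2$. This bound is optimal in every dimension $n\ge3$, and nothing is assumed about the topological entropy. In particular, a hyperbolic $4$-manifold with finitely generated fundamental group is geometrically finite if and only if its essential spectrum lies above $2$.

If the manifold is locally symmetric of dimension $2m$, with fundamental group of type $FP_m$, then its entropy at infinity stays uniformly below the volume entropy. Such a manifold is therefore strongly positively recurrent whenever its topological entropy is large enough.
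\end{abstract}

\section{Introduction}

On a noncompact negatively curved manifold $M$, part of the complexity of the geodesic flow may come from orbits that travel far from every compact set. This part is measured by the {\em entropy at infinity} $\dinf$, where $\Gamma=\pi_1(M)$.

In~\cite{ST}, Schapira and Tapie defined this number as the growth rate of geodesic excursions outside large compact sets. In~\cite{GST}, Gouëzel, Schapira and Tapie proved that it is also the largest entropy that a sequence of invariant probability measures can retain while losing all its mass. When $\dinf$ is smaller than the critical exponent $\delta_\Gamma$, the manifold is called {\em strongly positively recurrent}. Its Bowen-Margulis-Sullivan measure is then finite and exponentially recurrent.

This theory takes the value of $\dinf$ as an input, and that value is known in few cases. For a geometrically finite manifold, it is the largest critical exponent of a parabolic subgroup, or $-\infty$ if there is no cusp~\cite[Section 7]{ST}. For an infinite Galois cover, it equals $\delta_\Gamma$~\cite[Corollary 7.5]{GST}. The purpose of this paper is to show that the abstract group $\Gamma$ restricts $\dinf$, both from below and from above.

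\medskip
{\bf Standing assumptions:} {\em $M=\tM/\Gamma$ is a complete connected Riemannian manifold whose sectional curvature lies in $[-b^2,-1]$ for some $b\ge1$, and $\Gamma$ is nonelementary.} Our proofs need no bound on the derivatives of the curvature.
\medskip

Here is our main result.

\begin{theo}\label{th:main}
If $\Gamma$ is finitely generated and $\dinf<2$, then $M$ is geometrically finite.
\end{theo}

The constant is optimal in every dimension $n\ge3$. Indeed, the fiber group of a closed hyperbolic $3$-manifold fibering over the circle acts on $\bbH^3\subset\bbH^n$. It is finitely generated and geometrically infinite, and it satisfies $\dinf=\delta_\Gamma=2$.

For hyperbolic $3$-manifolds, geometric infiniteness has long been known to force a large exponent, by the works of Canary~\cite{Canary} and Bishop and Jones~\cite{BJ}, together with the tameness theorem~\cite{Agol,CaGa}. These arguments rest on tameness or on the Ahlfors finiteness theorem, which both fail in higher dimensions~\cite{KP}. Kapovich conjectured in~\cite[Section 10]{KaS} that a finitely generated discrete subgroup of $\Isom(\bbH^n)$ is geometrically finite when its limit set has Hausdorff dimension less than $2$. In~\cite[Problem 1.6]{KaH}, he asked the same question under the assumption $\delta_\Gamma<1$. Chang, Qing and Yang~\cite{CQY} treated conformally finite groups. Liu and Wang~\cite{LW1} treated sufficiently small $\delta_\Gamma$, and recently reached $\delta_\Gamma<1$ in~\cite{LW2}; see also~\cite{Hou}.

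As $\dinf\le\delta_\Gamma\le\dim_H\Lambda_\Gamma$, the conjectured statement follows from Theorem~\ref{th:main} and Selberg's lemma. The point of the theorem, however, is that $\delta_\Gamma$ is arbitrary. Smallness of $\delta_\Gamma$ can only be a sufficient condition for geometric finiteness, since lattices have maximal exponent. The entropy at infinity gives characterizations. Combining Theorem~\ref{th:main} with the value of $\dinf$ for geometrically finite manifolds, and recalling that a real hyperbolic cusp of rank $k$ has exponent $k/2$, we get the following.

\begin{coro}\label{cor:values}
Assume that $\Gamma$ is finitely generated.
\begin{enumerate}
\item If $\Gamma$ has no parabolic element, then $M$ is convex-cocompact if and only if $\dinf<2$.
\item If $M$ is real hyperbolic, then $\dinf\in\{-\infty,\frac12,1,\frac32\}$ or $\dinf\ge2$.
\end{enumerate}
\end{coro}

Let $\less(M)\in[0,+\infty]$ be the bottom of the essential spectrum of the Laplacian. A geometrically finite hyperbolic $n$-manifold satisfies $\less(M)\ge(n-1)^2/4$, see~\cite{LP,Ham}. In dimension $4$ we obtain a converse, analogous to Canary's theorem in dimension $3$.

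\begin{coro}\label{cor:dim4}
Let $M$ be a real hyperbolic $4$-manifold with finitely generated fundamental group. Then
\[
M\text{ is geometrically finite}\iff\dinf<2\iff\less(M)>2\,.
\]
\end{coro}

Our second theorem concerns large values of $\dinf$. Corlette~\cite{Cor} proved that the critical exponent of a quaternionic hyperbolic manifold of infinite volume and dimension at least $8$ stays uniformly below the volume entropy. There is no such gap in real or complex hyperbolic geometry. We show that it reappears at infinity, in even dimension, under a finiteness assumption. Recall that a group is of type $FP_m$ if, for instance, it has a classifying space with finite $m$-skeleton. Finitely presented groups are of type $FP_2$.

\begin{theo}\label{th:upper}
Let $X$ be a negatively curved symmetric space of real dimension $2m$ and volume entropy $h$. There exists $\varepsilon=\varepsilon(X)>0$ such that every manifold $M=X/\Gamma$ with $\Gamma$ of type $FP_m$ satisfies
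\[
\dinf\le h-\varepsilon\,.
\]
In particular, if $\delta_\Gamma>h-\varepsilon$, then $M$ is strongly positively recurrent.
\end{theo}

The fiber groups above show that the parity of the dimension matters. Moreover, $FP_m$ cannot be replaced by $FP_{m-1}$: by~\cite{LIP}, some closed complex hyperbolic manifolds of real dimension $2m$ have infinite cyclic covers with fundamental group of type $FP_{m-1}$, and such covers satisfy $\dinf=\delta_\Gamma=h$. The closest earlier result is due to L.~Bowen~\cite{Bowen}. He deduced a uniform bound on the Cheeger constant from the asymptotic {\em vanishing} of the middle Betti numbers, and Theorem~\ref{th:upper} localizes his idea at infinity.

Geometrically finite real hyperbolic manifolds are strongly positively recurrent~\cite{DOP,ST}. Our two theorems and~\cite[Theorem 1.4]{GST} therefore give the following criterion.

\begin{coro}
There exists $\varepsilon>0$ such that every real hyperbolic $4$-manifold with finitely presented fundamental group and $\delta_\Gamma\notin[2,3-\varepsilon]$ is strongly positively recurrent, and has finite Bowen-Margulis-Sullivan measure.
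\end{coro}

Let us describe the proof of Theorem~\ref{th:main}. The number $2$ is the exponent of $\ell^2$. It is a classical idea that Lipschitz functions on the boundary define $\ell^p$-cocycles when $p$ exceeds the growth rate, see~\cite{BP}. We would like to attach such a cocycle to each remote thick region of the convex core, and to contradict finite generation by counting von Neumann dimensions. When $\delta_\Gamma\ge2$, however, these cocycles need not be square summable, and the first $L^2$-Betti number of $\Gamma$ may vanish. We therefore cut them off in the shadow of a compact set. The resulting cochains are square summable because $\dinf<2$, but they fail to be closed, even arbitrarily far out in $M$. The main step is to construct them so that all these defects together factor exactly through one module of finite rank. It uses Cannon's cone types~\cite{Cannon}.

Section~\ref{sec:prelim} contains preliminaries. In Section~\ref{sec:balanced}, we find remote points from which the excursions can be counted uniformly. Section~\ref{sec:test} constructs the test functions, and Section~\ref{sec:main} proves Theorem~\ref{th:main}. Section~\ref{sec:upper} contains the proofs of Corollary~\ref{cor:dim4} and Theorem~\ref{th:upper}. The latter does not depend on Sections~\ref{sec:balanced} to~\ref{sec:main}.

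\section{Negative curvature, entropy at infinity}\label{sec:prelim}

\subsection{Geometric preliminaries}

Let $o\in\tM$ be an origin and $p_\Gamma:\tM\to M$ the projection. Write $(x|z)_w=\frac12(d(w,x)+d(w,z)-d(x,z))$. As $\tM$ is CAT$(-1)$, there is a universal integer $\kappa_0\ge1$ such that
\begin{equation}\label{eq:hyp}
(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\kappa_0\,,\qquad (x|z)_w\le d(w,[x,z])\le(x|z)_w+\kappa_0\,,
\end{equation}
and such that each side of a geodesic triangle contains a point within $\kappa_0$ of both other sides.

If $A$ is a bounded Lipschitz function on $\tM$, let $\int_x^zA$ be its integral along $[x,z]$. By exponential convergence of geodesics (see~\cite[Lemma 3.2]{PPS}), for every $r$ there is a constant $C(A,r)$ such that
\begin{equation}\label{eq:dist}
\Bigl|\int_x^zA-\int_{x'}^{z'}A\Bigr|\le C(A,r)\qquad\text{if }d(x,x')\le r\text{ and }d(z,z')\le r\,.
\end{equation}

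The normalization of the curvature enters through the next lemma.

\begin{lemm}\label{lem:div}
Let $\ell\ge1$. If $x$ and $z$ are joined by a path of length at most $\ell$ which stays at distance at least $R$ from $w$, then $(x|z)_w\ge R-\log\ell-1$.
\end{lemm}

\begin{proof}
We may assume that $R'=R-\log\ell$ is positive. The radial projection to the sphere of radius $R'$ about $w$ multiplies the length of the path by at most $\sinh R'/\sinh R\le1/\ell$. Hence $d(x,z)\le d(w,x)+d(w,z)-2R'+1$.
\end{proof}

The {\em convex core} of $M$ is the quotient of the convex hull of the limit set $\Lambda_\Gamma$. The manifold is {\em geometrically finite} if the thick part of its convex core, for some thickness parameter below the Margulis constant, is compact. Equivalent definitions are given in~\cite{Bowditch}. We call {\em chord} a segment joining two points of $\Gamma o$, and we set
\[
n_r(x)=\#\{\gamma\in\Gamma\;;\;d(x,\gamma x)\le r\}\,.
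\]

\begin{lemm}\label{lem:thick}
Assume that $M$ is geometrically infinite. For every $r>0$, there exist $n_0$ and points $x$ lying on chords, with $n_r(x)\le n_0$ and $d(x,\Gamma o)$ arbitrarily large.
\end{lemm}

\begin{proof}
The convex hull of $\Lambda_\Gamma$ contains points $x'$, arbitrarily far from $\Gamma o$, at which the injectivity radius of $M$ is bounded from below. The union of all chords is quasiconvex, so its closed convex hull lies within a bounded distance $c$ of it~\cite[Proposition 2.5.4]{Bowditch}. Thus $x'$ is within $c$ of a point $x$ of a chord. Finally $n_r(x)\le n_{r+2c}(x')$, which is bounded by volume comparison.
\end{proof}

\subsection{Entropy at infinity and wells}

For a nonempty compact set $\tK\subset\tM$, let $\Gamma_{\tK}$ be the set of $\gamma\in\Gamma$ for which there are $x,y\in\tK$ such that the open segment $(x,\gamma y)$, possibly empty, is disjoint from $\Gamma\tK$. Let $\delta_{\Gamma_{\tK}}$ be the critical exponent of the series $\sum_{\gamma\in\Gamma_{\tK}}e^{-sd(o,\gamma o)}$. Following~\cite{ST,GST}, we set
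\[
\dinf=\inf_{\tK}\delta_{\Gamma_{\tK}}\,.
\]
A deep potential well brings the pressure down to nearly $\dinf$. This is~\cite[Proposition 7.13]{GST}. We include a direct proof of the form that we need.

\begin{lemm}\label{lem:well}
Let $s_0>\max(\dinf,0)$. There is a $\Gamma$-invariant Lipschitz function $A\ge0$ on $\tM$, supported in a bounded neighborhood of $\Gamma o$, such that
\[
\sum_{\gamma\in\Gamma}e^{-s_0d(o,\gamma o)-\int_o^{\gamma o}A}<\infty\,.
\]
\end{lemm}

\begin{proof}
Choose $\tK$ with $\delta_{\Gamma_{\tK}}<s_0$. By~\eqref{eq:dist}, we may assume that $o\in\tK$. Let $F$ be the finite set of $g\in\Gamma$ with $d(\tK,g\tK)\le1$. Then $Z=\sum_{g\in F\Gamma_{\tK}}e^{-s_0d(o,go)}$ is finite. Take $A$ equal to a constant $\beta$ on the $1$-neighborhood of $\Gamma\tK$ and to $0$ outside its $2$-neighborhood.

Let $c:[0,T]\to\tM$ be the geodesic from $o$ to $\gamma o\ne o$. Set $t_0=0$, let $t_{i+1}$ be the first time $t\ge\min(t_i+1,T)$ with $c(t)\in\Gamma\tK$, and stop when $t_n=T$. Choose $g_i$ with $c(t_i)\in g_i\tK$, $g_0=1$ and $g_n=\gamma$. By considering the last visit to $\Gamma\tK$ during $[t_i,\min(t_i+1,T)]$, we see that $g_i^{-1}g_{i+1}\in F\Gamma_{\tK}$. Moreover,
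\[
T\ge\sum_{i<n}\bigl(d(g_io,g_{i+1}o)-2\diam\tK\bigr)\qquad\text{and}\qquad\int_o^{\gamma o}A\ge\beta(n-1)\,.
\]
The series is thus bounded by $1+e^\beta\sum_{n\ge1}\bigl(Ze^{2s_0\diam\tK-\beta}\bigr)^n$, which is finite for large $\beta$.
\end{proof}

\subsection{A rank inequality}

The next lemma is a standard computation with von Neumann dimensions, see~\cite[Chapter 1]{Luck}. All Hilbert spaces are real, and $e_x$ denotes the basis vector indexed by $x$.

\begin{lemm}\label{lem:rank}
Let $\Gamma$ act freely on two sets $Y$ and $\calT$, with finitely many orbits. Let $(a_y)_{y\in Y}$ and $(b_y)_{y\in Y}$ be equivariant families in $\ell^2(\calT)$. Assume that for all $x\in Y$,
\[
\langle b_x,a_x\rangle\ge c>0\qquad\text{and}\qquad\sum_{y\in Y}\langle b_x,a_y\rangle^2\le C\,.
\]
Then $\#(Y/\Gamma)\le Cc^{-2}\,\#(\calT/\Gamma)$.
\end{lemm}

\begin{proof}
The pairs $(b,u)\in\ell^2(\calT)\oplus\ell^2(Y)$ such that $u(y)=\langle b,a_y\rangle$ for all $y$ form a closed invariant subspace $\mathcal H$. Let $E$ be the closure of its projection to $\ell^2(Y)$. The polar decomposition of this projection embeds $E$ isometrically and equivariantly in $\mathcal H$. The projection of $\mathcal H$ to $\ell^2(\calT)$ is injective, so $\mathcal H$ embeds likewise in $\ell^2(\calT)$. We obtain an equivariant partial isometry $U:\ell^2(Y)\to\ell^2(\calT)$ with initial space $E$.

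The vector $u_x=(\langle b_x,a_y\rangle)_{y\in Y}$ belongs to $E$. Hence $c\le\langle u_x,e_x\rangle=\langle Uu_x,Ue_x\rangle\le\sqrt C\,\|Ue_x\|$. Summing $\langle Ue_x,e_t\rangle^2$ over $(Y\times\calT)/\Gamma$ in two ways gives
\[
\frac{c^2}{C}\,\#(Y/\Gamma)\le\sum_{x\in Y/\Gamma}\|Ue_x\|^2=\sum_{t\in\calT/\Gamma}\|U^*e_t\|^2\le\#(\calT/\Gamma)\,.\qedhere
\]
\end{proof}

\section{Geometrically infinite manifolds have remote balanced points}\label{sec:balanced}

Until the end of Section~\ref{sec:main}, we assume that $\dinf<2$. Fix $s_0$ and $s$ with $\max(\dinf,0)<s_0<s<2$, and let $A$ be given by Lemma~\ref{lem:well}. Denoting by $\mathcal D_a$ the Dirac mass at $a$, set
\[
W(x,z)=e^{-sd(x,z)-\int_x^zA}\,,\qquad P(x)=\sum_{a\in\Gamma o}W(x,a)\,,\qquad\mu_x=\frac1{P(x)}\sum_{a\in\Gamma o}W(x,a)\,\mathcal D_a\,.
\]
The function $P$ is finite and $\Gamma$-invariant, and $\gamma_*\mu_x=\mu_{\gamma x}$. By~\eqref{eq:hyp} and~\eqref{eq:dist}, there is $C_1\ge1$ such that
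\begin{equation}\label{eq:mult}
C_1^{-1}\le\frac{W(u,a)}{W(u,x)W(x,a)}\le C_1\qquad\text{whenever }(u|a)_x\le3\kappa_0\,.
\end{equation}
We set $r_0=\frac2s\log(2C_1)+16\kappa_0$, and write $n(x)$ for $n_{r_0}(x)$.

The series $\sum_\gamma W(x,\gamma y)$ always converges, but we need bounds that stay uniform when $x$ and $y$ go to infinity in $M$. Such bounds hold at points where $\mu_x$ is not concentrated in one direction.

\begin{defi}
Let $H(x,z)=\{a\in\Gamma o\;;\;(a|z)_x>2\kappa_0\}$. A point $x$ is {\em $\eta$-balanced} if $\mu_x(H(x,z))\le1-\eta$ for all $z\in\tM$.
\end{defi}

The following argument is that of Sullivan's shadow lemma~\cite{Sull}.

\begin{lemm}\label{lem:count}
Let $x,y$ be $\eta$-balanced, with $n(x),n(y)\le n_0$. Then for all $t\ge0$,
\[
\sum_{\gamma\in\Gamma,\ t\le d(x,\gamma y)<t+1}W(x,\gamma y)\le C_1n_0/\eta\,.
\]
\end{lemm}

\begin{proof}
By~\eqref{eq:mult}, for every $\gamma$,
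\[
\sum_{a\notin H(\gamma y,x)}W(x,a)\ge C_1^{-1}\eta\,W(x,\gamma y)P(y)\,.
\]
If $a\notin H(\gamma y,x)$, then $\gamma y$ is within $3\kappa_0$ of $[x,a]$. For fixed $a$, the points $\gamma y$ of our sum with this property are at mutual distance at most $12\kappa_0+1\le r_0$, so there are at most $n_0$ of them. The sum is therefore at most $C_1n_0\eta^{-1}P(x)/P(y)$. It is symmetric in $x$ and $y$, so we may assume that $P(x)\le P(y)$.
\end{proof}

\begin{prop}\label{prop:balanced}
Assume that $M$ is geometrically infinite. There exist $\eta>0$, $n_0$, and $\eta$-balanced points $x$ lying on chords, with $n(x)\le n_0$ and $d(x,\Gamma o)$ arbitrarily large.
\end{prop}

The idea is to walk along a chord, away from the direction in which $\mu_x$ is concentrated. If we meet no balanced point, then we never enter the thin part, and $P$ decreases too fast.

\begin{proof}
Let $n_0$ be given by Lemma~\ref{lem:thick} for $r=r_0$. Fix $\ell>r_0+3\kappa_0$ with $2C_1e^{-(s-s_0)\ell}\le\frac12$. By~\eqref{eq:dist}, there is $C_2\ge1$ such that $W(u,a)\le C_2e^{-sd(u,x)}W(x,a)$ whenever $d(u,x)\le\ell+r_0$. Set $\eta=1/(8C_1C_2)$.

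Suppose that the conclusion fails. Then there is $\rho>\ell$ such that no point $x$ of a chord with $n(x)\le n_0$ and $d(x,\Gamma o)\ge\rho$ is $\eta$-balanced. Increasing $\rho$, we may assume that $A$ vanishes on $B(x,\ell+r_0)$ whenever $d(x,\Gamma o)\ge\rho$.

\medskip
{\em Step 1.} Let $x,x',x''$ be consecutive points on a geodesic, with spacing $\ell$. Assume that $d(x,\Gamma o)\ge\rho$ and that
\begin{equation}\label{eq:away}
\text{there is $z$ with }\ \mu_x(H(x,z))>1-\eta\ \text{ and }\ (z|x')_x\le\kappa_0\,.
\end{equation}
We claim that
\begin{enumerate}
\item[(a)] $P(x')\le2C_1e^{-s\ell}P(x)$;
\item[(b)] $n(x')\le n(x)$;
\item[(c)] if $x'$ is not $\eta$-balanced, then the pair $(x',x'')$ also satisfies~\eqref{eq:away}.
\end{enumerate}

Write $H=H(x,z)$. For $a\in H$, \eqref{eq:hyp} gives $(x'|a)_x\le2\kappa_0$. Let $u$ satisfy $d(u,x')\le r_0$. As $(x'|u)_x\ge\ell-r_0>3\kappa_0$, we get $(u|a)_x\le3\kappa_0$ for all $a\in H$. Moreover $W(u,x)=e^{-sd(u,x)}$. We estimate $W(u,a)$ by~\eqref{eq:mult} when $a\in H$, and by the definition of $C_2$ otherwise. This yields
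\begin{equation}\label{eq:Pu}
\frac1{2C_1}\le\frac{P(u)}{e^{-sd(u,x)}P(x)}\le2C_1\qquad\text{and}\qquad\mu_u(H)\ge\frac34\,.
\end{equation}
Taking $u=x'$ proves (a).

For (b), let $g\in\Gamma$ satisfy $d(x',gx')\le r_0$, and set $u=gx'$. Since $P(u)=P(x')$, \eqref{eq:Pu} gives $|d(u,x)-\ell|\le\frac2s\log(2C_1)$, whereas $d(u,gx)=\ell$. Both $H$ and $g^{-1}H$ have $\mu_{x'}$-measure at least $\frac34$, so there is $a\in H$ with $ga\in H$. Then $(u|ga)_x\le3\kappa_0$ and $(u|ga)_{gx}=(x'|a)_x\le3\kappa_0$. Thus $x$ and $gx$ are both within $4\kappa_0$ of $[u,ga]$. Comparing their distances to $u$, we get $d(x,gx)\le r_0$, as required.

For (c), let $z'$ satisfy $\mu_{x'}(H(x',z'))>1-\eta$, and pick $a\in H\cap H(x',z')$. Then $(a|x)_{x'}=\ell-(a|x')_x>2\kappa_0$, so that $(x|z')_{x'}>\kappa_0$. As $(x|x'')_{x'}=0$, \eqref{eq:hyp} forces $(z'|x'')_{x'}\le\kappa_0$.

\medskip
{\em Step 2.} Take $x_0$ on a chord, very far from $\Gamma o$, with $n(x_0)\le n_0$. Let $(x_i)_{i\in\mathbb Z}$ be spaced by $\ell$ on the geodesic extending this chord. The point $x_0$ is not $\eta$-balanced, and $(x_{-1}|x_1)_{x_0}=0$. By~\eqref{eq:hyp}, after reversing the orientation if necessary, $(x_0,x_1)$ satisfies~\eqref{eq:away}.

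Let $j>0$ be the first index with $d(x_j,\Gamma o)<\rho$. As $\rho>\ell$, it exists, and $x_0,\dots,x_j$ lie on the chord. Step 1 applies inductively and gives
\[
P(x_j)\le(2C_1e^{-s\ell})^jP(x_0)\,.
\]
On the other hand, $A$ vanishes on $[x_0,x_j]$. For every $a$, this segment contains a point within $\kappa_0$ of $[x_0,a]$ and of $[x_j,a]$. By~\eqref{eq:dist}, the difference $\int_{x_0}^aA-\int_{x_j}^aA$ is uniformly bounded. Therefore
\[
P(x_0)\le\sum_{a\in\Gamma o}e^{-s_0d(x_0,a)-\int_{x_0}^aA}\le Ce^{s_0j\ell}\sum_{a\in\Gamma o}e^{-s_0d(x_j,a)-\int_{x_j}^aA}\le C(\rho)e^{s_0j\ell}\,.
\]
We obtain $P(x_j)\le C(\rho)2^{-j}$. But $P$ is bounded away from $0$ on the $\rho$-neighborhood of $\Gamma o$, and $j$ is as large as we wish. This is a contradiction.
\end{proof}

\section{Test functions with finitely many germs}\label{sec:test}

In this section, we attach to a point $y$ a function $f_y$ which separates two directions issued from $y$. Its oscillation at distance $t$ from $y$ is at most of order $e^{-\alpha t}$, with $\alpha$ close to $1$. A smooth function of the visual angle would have these properties. We need in addition that the behavior of $f_y$ behind a point be determined by a finite amount of information at this point. For this reason, we work with integers on a graph.

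\subsection{A discrete model}

Fix $L\ge2$ so large that $\alpha=\frac{L-1}{L+2}$ satisfies $2\alpha>s$. Let $\calV\subset\tM$ be the preimage of a maximal $1$-separated subset of $M$ containing $p_\Gamma(o)$. Join two distinct points of $\calV$ by an edge when their distance is at most $L+2$. This graph is locally finite, and $\Gamma$ acts freely on its vertices. Its distance $D$ satisfies
\begin{equation}\label{eq:qi}
L\,(D-1)\le d\le(L+2)\,D\,.
\end{equation}
Let $[v|v']_y$ be the Gromov product for $D$, and let $B_D$ denote closed balls for $D$. The {\em depth} of a vertex is $|v|=D(v,\Gamma o)$.

The graph is quasi-isometric to $\tM$, hence hyperbolic. By~\cite[Chapter III.H.1]{BH}, there is an integer $\kappa\ge1$ with the following properties.
\begin{enumerate}
\item[(G1)] On two graph geodesics from $y$ to $v$ and $v'$, the vertices at distance $i\le[v|v']_y$ from $y$ are at $D$-distance at most $\kappa$.
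\item[(G2)] The vertex set of a graph geodesic from $u$ to $v$ is at Hausdorff distance at most $\kappa$ from $[u,v]$ in $\tM$.
\end{enumerate}
We call {\em cell} a closed edge path $\sigma$ of length at most $2\kappa+2$, with a base vertex $v_\sigma$. All its vertices are within $2\kappa$ of $v_\sigma$. Property (G1) has two consequences.
\begin{enumerate}
\item[(G3)] Each vertex of a graph geodesic from $y$ to $v$ is within $D(v,v')+\kappa$ of any graph geodesic from $y$ to $v'$.
\item[(G4)] Every finite real $1$-cycle is a linear combination of cells.
\end{enumerate}
For (G4), join the vertices of a closed path to a fixed vertex by geodesics. By (G1), each of the resulting triangles can be cut into cells by paths of length at most $\kappa$.

Choose $\Gamma$-equivariantly a total order on the neighbors of each vertex. Fix a vertex $y$. The {\em level} of $v$ is $D(y,v)$. The {\em parent} of $v\ne y$ is its first neighbor of smaller level. Iterating, we obtain a graph geodesic from $y$ to $v$, the {\em ancestral path}. Its vertices, including $y$ and $v$, are the {\em ancestors} of $v$, and we say that $v$ {\em descends} from them.

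Set $r=4\kappa+4\kappa_0+2$. Given a large integer $k$, set
\[
q=\lceil e^{(L-1)k}\rceil\,,\qquad S_j=S_j(y)=\{v\;;\;D(y,v)=jk\}\,,
\]
and let $\pi:S_{j+1}\to S_j$ be the ancestor map. Two vertices of $S_j$ are {\em close} if their $D$-distance is at most $r$. A {\em string} of length $i$ is a sequence of $i+1$ vertices of $S_j$, each close to the next. Let $d_j(z,z')\in\mathbb N\cup\{\infty\}$ be the least length of a string from $z$ to $z'$.

\begin{lemm}\label{lem:contract}
If $k$ is large enough, then for all $y$ and $j$, and all $z,z'\in S_{j+1}$ with $d_{j+1}(z,z')\le q+1$, the vertices $\pi z$ and $\pi z'$ are close.
\end{lemm}

\begin{proof}
Let $w=\pi z$. Every vertex of $S_{j+1}$ is at $d$-distance at least $L(k-1)$ from $w$. A shortest string thus yields a path in $\tM$ from $z$ to $z'$, of length at most $(q+1)r(L+2)$, which stays at distance at least $L(k-1)-r(L+2)$ from $w$. Lemma~\ref{lem:div} gives $(z|z')_w\ge k-C$, with $C$ independent of $k$. For large $k$, this exceeds $\kappa+\kappa_0$.

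By (G2), $(y|z)_w\le\kappa$. Hence $(y|z')_w\le\kappa+\kappa_0$ and $d(w,[y,z'])\le\kappa+2\kappa_0$, by~\eqref{eq:hyp}. By (G2) and~\eqref{eq:qi}, some ancestor of $z'$ is at $D$-distance at most $r/2$ from $w$. Its level differs from $jk$ by at most $r/2$, so that $D(w,\pi z')\le r$.
\end{proof}

\subsection{Construction of the test functions}

A {\em marked vertex} is a vertex $y$ with $|y|>k$, together with two points $o^-,o^+\in\Gamma o$ such that $d(y,[o^-,o^+])\le1$. Let $z^\pm\in S_1$ be the ancestors of $o^\pm$. As $(o^-|o^+)_y\le1$, (G2) gives $d(z^-,z^+)\ge2L(k-1)-4\kappa-2$.

We now fix $k\ge r$ so large that Lemma~\ref{lem:contract} holds, and that $z^-$ and $z^+$ are never close. With $\lambda=q^{1/k}$, we have
\begin{equation}\label{eq:lambda}
\lambda^{-D(u,v)}\le e^{-\alpha d(u,v)}\,.
\end{equation}

Given a marked vertex $y$, define functions $\varphi_j$ on $S_j$, for $j\ge1$, as follows. The function $\varphi_1$ equals $1$ on the vertices close to $z^+$, and $0$ elsewhere. Then
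\begin{equation}\label{eq:rec}
\varphi_{j+1}(z)=\min\bigl\{q\,\varphi_j(\pi z')+d_{j+1}(z,z')\;;\;z'\in S_{j+1},\ d_{j+1}(z,z')\le q\bigr\}\,.
\end{equation}
These functions take nonnegative integer values.

\begin{lemm}\label{lem:phi}
The values of $\varphi_j$ at close vertices differ by at most $1$, and $0\le q\varphi_j(\pi z)-\varphi_{j+1}(z)\le q$ for all $z\in S_{j+1}$.
\end{lemm}

\begin{proof}
The first assertion is clear for $j=1$. Assume that it holds for $j$. By Lemma~\ref{lem:contract}, every competitor $z'$ in~\eqref{eq:rec} satisfies $\varphi_j(\pi z')\ge\varphi_j(\pi z)-1$. As $z$ itself is a competitor, the second assertion follows.

The same inequality shows that a competitor with $d_{j+1}(z,z')=q$ does no better than $z$. The minimum is thus attained at some $z'$ with $d_{j+1}(z,z')\le q-1$. This $z'$ is a competitor for every $z''$ close to $z$, so that $\varphi_{j+1}(z'')\le\varphi_{j+1}(z)+1$.
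\end{proof}

For a vertex $v$, let $j=\lfloor D(y,v)/k\rfloor$ and let $\bar v$ be its ancestor in $S_j$. Set
\[
f_y(v)=q^{1-j}\varphi_j(\bar v)\ \text{ if }j\ge1\,,\qquad f_y(v)=0\ \text{ if }j=0\,.
\]
The construction is $\Gamma$-equivariant.

\begin{prop}\label{prop:f}
We have $0\le f_y\le1$, $f_y(y)=f_y(o^-)=0$ and $f_y(o^+)=1$. For all vertices $v,v'$,
\begin{equation}\label{eq:holder}
|f_y(v)-f_y(v')|\le5q^2\lambda^{-[v|v']_y}\,.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:phi}, $f_y$ is nonincreasing along ancestral paths from level $k$ on. Hence $0\le f_y\le1$ and $f_y(o^-)=0$. By induction, $\varphi_j=q^{j-1}$ on all vertices close to the ancestor $w_j\in S_j$ of $o^+$. Indeed, if $z$ is close to $w_{j+1}$, then each competitor $z'$ satisfies $d_{j+1}(w_{j+1},z')\le q+1$, so that $\pi z'$ is close to $w_j$. Thus $f_y(o^+)=1$.

Let $j=\lfloor[v|v']_y/k\rfloor$. Inequality~\eqref{eq:holder} is trivial if $j=0$. Otherwise, the ancestors of $v$ and $v'$ in $S_j$ are close by (G1), so the values of $f_y$ there differ by at most $q^{1-j}$. Between each of these ancestors and $v$ or $v'$, the function varies by at most $\sum_{i\ge j}q^{1-i}\le2q^{1-j}$. The total is at most $5q^{1-j}$.
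\end{proof}

\section{Small entropy at infinity implies geometric finiteness}\label{sec:main}

In this section we assume moreover that $\Gamma$ is finitely generated, and we prove Theorem~\ref{th:main}. We first state two propositions and deduce the theorem from them.

\subsection{Truncated cochains}

Call a pair of vertices $(u,v)$ {\em clear} if $A$ vanishes on $[u,v]$. For such a pair, \eqref{eq:lambda} gives
\begin{equation}\label{eq:clear}
\lambda^{-2D(u,v)}\le e^{-(2\alpha-s)d(u,v)}\,W(u,v)\,.
\end{equation}
Fix an integer $R$ so large that:
\begin{itemize}
\item the subgraph spanned by $\calK=\{v\;;\;|v|\le R\}$ is connected;
\item the endpoints of a graph geodesic whose vertices all have depth $>R-3\kappa$ form a clear pair.
\end{itemize}
The second condition holds for large $R$ by (G2). The first holds as soon as $R\ge D(o,go)$ for all $g$ in a finite generating set. This is our only use of finite generation.

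Set $R^+=R+5\kappa+k$. A {\em source} is a marked vertex $y$ with $|y|>R^+$. A vertex is {\em visible} from $y$ if none of its ancestors belongs to $\calK$. On oriented edges, define
\[
\omega_y(v,v')=\begin{cases}f_y(v')-f_y(v)&\text{if $v$ and $v'$ are both visible from $y$,}\\0&\text{otherwise,}\end{cases}
\]
and extend $\omega_y$ linearly to finite $1$-chains. In the rest of this section, the constants $C$ do not depend on the sources.

\begin{prop}\label{prop:cycles}
For every source $x$, there is a finite real $1$-cycle $\zeta_x$ with the following properties.
\begin{enumerate}
\item $|\omega_x(\zeta_x)-\frac14|\le C\lambda^{-|x|}$.
\item For every source $y$, we have $|\omega_y(\zeta_x)|\le C(1+D(x,y))\lambda^{-D(x,y)}$. Moreover, $\omega_y(\zeta_x)=0$ unless $(x,y)$ is clear.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:factor}
There exist a set $\calT$ on which $\Gamma$ acts freely with finitely many orbits, and an equivariant family of vectors $a_y\in\ell^2(\calT)$ indexed by the sources, with the following property. For every finite real $1$-cycle $\zeta$, there is $b(\zeta)\in\ell^2(\calT)$ such that
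\[
\omega_y(\zeta)=\langle b(\zeta),a_y\rangle\qquad\text{for all sources }y\,.
\]
\end{prop}

The first proposition says that the matrix $(\omega_y(\zeta_x))$ is concentrated near its diagonal. The second one says that it has bounded rank over $\Gamma$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Assume that $M$ is geometrically infinite. Let $N\ge1$, and let $T$ be large. Proposition~\ref{prop:balanced} provides $\eta$-balanced points $x_1,\dots,x_N$ on chords, with $n(x_i)\le n_0$, whose orbits are at distance at least $T$ from each other and from $\Gamma o$. The constants $\eta$ and $n_0$ depend neither on $N$ nor on $T$. Choose a vertex $y_i$ within $1$ of $x_i$, and mark it with the endpoints of the chord. For large $T$, the $y_i$ are sources lying in distinct orbits. Let $Y$ be the union of these orbits, and set $b_{\gamma y_i}=\gamma\,b(\zeta_{y_i})$.

For large $T$, we have $\langle b_{y_i},a_{y_i}\rangle=\omega_{y_i}(\zeta_{y_i})\ge\frac18$. Let $\varepsilon=\alpha-s/2>0$. By Proposition~\ref{prop:cycles}, \eqref{eq:qi}, \eqref{eq:clear}, \eqref{eq:dist} and Lemma~\ref{lem:count},
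\[
\sum_{y\in\Gamma y_j}\omega_y(\zeta_{y_i})^2\le C\sum_{\gamma\in\Gamma}e^{-\varepsilon d(x_i,\gamma x_j)}W(x_i,\gamma x_j)\le C'e^{-\varepsilon d(x_i,\Gamma x_j)}\,,
\]
with $C'$ independent of $N$ and $T$. If $Ne^{-\varepsilon T}\le1$, it follows that $\sum_{y\in Y}\langle b_{y_i},a_y\rangle^2\le2C'$. By equivariance, Lemma~\ref{lem:rank} applies and gives $N\le128\,C'\,\#(\calT/\Gamma)$. This is absurd, since $N$ is arbitrary.
\end{proof}

\subsection{Construction of the cycles}

The cycle $\zeta_x$ is an average of rays from $x$ to $\calK$. The connectedness of $\calK$ allows us to spread these rays evenly over the level sets of $f_x$, and then to close them up.

\begin{proof}[Proof of Proposition~\ref{prop:cycles}]
Choose an edge path in $\calK$ from $o^-$ to $o^+$, the two points marking $x$. For $t\in(0,1)$, let $v_t$ be the first vertex of this path with $f_x(v_t)\ge t$. At the preceding vertex we have $f_x<t$, so $|f_x(v_t)-t|\le C\lambda^{-D(x,v_t)}$ by~\eqref{eq:holder}. Let $p_t$ be the ancestral path from $x$ to $v_t$, stopped at its first vertex in $\calK$, which we call $u_t$. Using~\eqref{eq:holder} again, we get
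\begin{equation}\label{eq:level}
|f_x(u)-t|\le C\lambda^{-D(x,u)}\qquad\text{for every vertex $u$ of $p_t$.}
\end{equation}
There are only finitely many paths $p_t$. The boundary of the chain $\int_{1/2}^1p_t\,dt-\int_0^{1/2}p_t\,dt$ is supported in $\calK$, since the contributions of $x$ cancel, and its coefficients sum to zero. As $\calK$ is connected, we obtain a cycle $\zeta_x$ by adding a finite chain in $\calK$. Every $\omega_y$ vanishes on this last chain.

All vertices of $p_t$ except $u_t$ are visible from $x$. Therefore $\omega_x(p_t)$ is the value of $f_x$ at the parent of $u_t$. By~\eqref{eq:level}, this value is $t+O(\lambda^{-|x|})$. The first assertion follows, since $\int_{1/2}^1t\,dt-\int_0^{1/2}t\,dt=\frac14$.

Let now $y$ be any source. If $\omega_y(p_t)\ne0$, then some vertex $u$ of $p_t$ is visible from both $x$ and $y$. By (G1), a graph geodesic from $x$ to $y$ lies within $\kappa$ of the union of the two ancestral paths of $u$. Hence $(x,y)$ is clear.

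Finally, set $n=D(x,y)$ and $i(t)=\lfloor[u_t|y]_x\rfloor\in\{0,\dots,n\}$. By~\eqref{eq:holder} and~\eqref{eq:level}, $|t-f_x(y)|\le C\lambda^{-i(t)}$. The set $\{t\;;\;i(t)=i\}$ thus has Lebesgue measure at most $C\lambda^{-i}$. For $t$ in this set, the vertex $u$ of $p_t$ at distance $l$ from $x$ satisfies $[u|y]_x\le\min(l,i+1)$, so that
\[
D(y,u)=n+l-2[u|y]_x\ge n-i+|l-i|-2\,.
\]
On an edge at $u$, we have $|\omega_y|\le C\lambda^{-D(y,u)}$ by~\eqref{eq:holder}. Summing over $l$ gives $|\omega_y(p_t)|\le C\lambda^{i-n}$. Therefore $|\omega_y(\zeta_x)|\le C\sum_{i=0}^n\lambda^{-i}\lambda^{i-n}=C(n+1)\lambda^{-n}$.
\end{proof}

\subsection{The defect of closedness has finite rank}

If all vertices of a cell $\sigma$ are visible from $y$, or if none is, then $\omega_y(\sigma)=0$. Otherwise, the ancestral path of $v_\sigma$ grazes $\calK$. We will cut this path when it first approaches $\calK$, and show that its second part remembers only a finite amount of information about the first one.

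An {\em entry} of a source $y$ is a vertex $w\in S_j(y)$ with $|w|\le R^+$, whose ancestors in $S_0,\dots,S_{j-1}$ all have depth $>R^+$. Then $j\ge1$, and all ancestors of $w$ have depth $>R+5\kappa$. A vertex descends from at most one entry.

Set $\rho=6\kappa+(q+1)r+k+1$. The {\em type} of $y$ at an entry $w\in S_j$ is the pair of functions
\[
D(y,\cdot)-jk\ \text{ on }B_D(w,\rho+\kappa)\,,\qquad\varphi_j-\varphi_j(w)\ \text{ on }S_j\cap B_D(w,2r)\,.
\]
Both take integer values. The first one is bounded by $\rho+\kappa$, and the second one by $2q$. The latter bound is clear if $j=1$. If $j\ge2$ and $w'\in S_j\cap B_D(w,2r)$, then $\pi w$ and $\pi w'$ are close by (G1), since $k\ge r$, and Lemma~\ref{lem:phi} applies.

Let $\calT$ be the set of pairs $(w,\tau)$ such that $w$ is an entry of some source with type $\tau$. The graph is locally finite, and there are finitely many orbits of vertices of depth at most $R^+$. Hence $\Gamma$ acts freely on $\calT$ with finitely many orbits.

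\begin{lemm}[Markov property]\label{lem:markov}
Let $w\in S_j(y)\cap S_{j'}(y')$ be an entry of two sources $y$ and $y'$, with the same type. Let $\sigma$ be a cell such that $v_\sigma$ descends from $w$ for $y$. Then $v_\sigma$ descends from $w$ for $y'$, and
\[
q^j\,\omega_y(\sigma)=q^{j'}\omega_{y'}(\sigma)\,.
\]
\end{lemm}

\begin{proof}
Write $\beta=D(y,\cdot)-jk$ and $\beta'=D(y',\cdot)-j'k$. Let $p$ be the part from $w$ to $v_\sigma$ of the ancestral path for $y$, and let $U$ be its closed $\rho$-neighborhood in the graph.

\medskip
{\em Step 1: $\beta=\beta'$ on $U$.} This is Cannon's argument. Suppose that a vertex $z$ satisfies $\beta(z)=\beta'(z)=D(w,z)$, and let $v\in B_D(z,\rho)$. Some geodesic from $y$ to $z$ passes through $w$. By (G3), a geodesic from $y$ to $v$ contains a vertex $u\in B_D(w,\rho+\kappa)$. As the types agree,
\[
\beta(v)=\beta(u)+D(u,v)=\beta'(u)+D(u,v)\ge\beta'(v)\,.
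\]
By symmetry, $\beta=\beta'$ on $B_D(z,\rho)$. Our assumption on $z$ holds for $z=w$, and it passes from each vertex of $p$ to the next. This proves Step 1.

It follows that a vertex which lies in $U$ together with all its neighbors has the same parent for $y$ and $y'$. In particular, $v_\sigma$ descends from $w$ for $y'$.

If $D(w,v_\sigma)<2\kappa$, all ancestors of $v_\sigma$, for either source, have depth $>R+3\kappa$. By (G3), all vertices of $\sigma$ are then visible from both sources, and both sides of the identity vanish. From now on we assume that $D(w,v_\sigma)\ge2\kappa$, and we fix a vertex $v$ of $\sigma$.

\medskip
{\em Step 2: $v$ is visible from $y$ if and only if it is visible from $y'$.} We have $[v|v_\sigma]_y\ge D(y,v_\sigma)-2\kappa\ge jk$. By (G1), the ancestors of $v$ for $y$ of level at most $D(y,v_\sigma)-2\kappa$ are within $\kappa$ of the ancestors of $v_\sigma$ of the same level. The other ones are within $6\kappa$ of $v_\sigma$.

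Thus the ancestors of $v$ with $\beta\ge0$ lie within $6\kappa$ of $p$. By Step 1, they are the same for both sources. The remaining ancestors, for either source, are within $\kappa$ of ancestors of $w$, so they do not belong to $\calK$. This proves Step 2.

\medskip
{\em Step 3: $q^j(f_y(v)-f_y(w))=q^{j'}(f_{y'}(v)-f_{y'}(w))$.} For $0\le ik\le\beta(v)$, let $v_i$ be the ancestor of $v$ with $\beta(v_i)=ik$. Denote with a prime the functions attached to $y'$. We claim that
\[
\varphi_{j+i}-q^i\varphi_j(w)=\varphi'_{j'+i}-q^i\varphi'_{j'}(w)\qquad\text{on the vertices close to }v_i\,.
\]
For $i=0$, this holds because the types agree and $D(v_0,w)\le\kappa\le r$. Assume it for $i$, and let $z$ be close to $v_{i+1}$. The strings used in~\eqref{eq:rec} to compute the value at $z$ stay within $(q+1)r$ of $v_{i+1}$. By the choice of $\rho$, these strings, and the map $\pi$ on their vertices, are the same for $y$ and $y'$. By Lemma~\ref{lem:contract}, for each competitor $z'$, the vertex $\pi z'$ is close to $v_i$. The claim for $i+1$ now follows from~\eqref{eq:rec}. Taking $i=\lfloor\beta(v)/k\rfloor$ and multiplying by $q^{1-i}$ proves Step 3.

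\medskip
By Steps 2 and 3, $q^j\omega_y$ and $q^{j'}\omega_{y'}$ agree on each edge of $\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:factor}]
Set $a_y(w,\tau)=q^{-j}=\lambda^{-D(y,w)}$ if $w\in S_j(y)$ is an entry of $y$ with type $\tau$, and $a_y(w,\tau)=0$ otherwise. This family is equivariant. If $w$ is an entry of $y$, then $(y,w)$ is clear. By~\eqref{eq:clear},
\[
\|a_y\|^2\le\sum_{|w|\le R^+}W(y,w)\,.
\]
This sum runs over finitely many orbits, so it is finite by Lemma~\ref{lem:well} and~\eqref{eq:dist}.

By (G4), it is enough to construct $b(\sigma)$ when $\sigma$ is a cell. Given $(w,\tau)\in\calT$, choose a source $y$ having $w\in S_j(y)$ as an entry with type $\tau$, and set
\[
b(\sigma)(w,\tau)=\begin{cases}q^j\omega_y(\sigma)&\text{if $v_\sigma$ descends from $w$ for $y$,}\\0&\text{otherwise.}\end{cases}
\]
By Lemma~\ref{lem:markov}, this does not depend on the choice of $y$.

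Suppose that this number is nonzero. Then some vertex of $\sigma$ is visible from $y$. By (G3), all ancestors of $v_\sigma$ have depth $>R-3\kappa$, so that $(w,v_\sigma)$ is clear. Moreover, \eqref{eq:holder} gives $|q^j\omega_y(\sigma)|\le Cq^j\lambda^{-D(y,v_\sigma)}=C\lambda^{-D(w,v_\sigma)}$. As the number of types at a vertex is bounded,
\[
\|b(\sigma)\|^2\le C\sum_{|w|\le R^+}W(w,v_\sigma)<\infty\,.
\]

Let finally $y$ be any source. If $v_\sigma$ descends from an entry of $y$, then only this entry contributes to $\langle b(\sigma),a_y\rangle$, and its contribution is $\omega_y(\sigma)$. Otherwise, $\langle b(\sigma),a_y\rangle=0$. In that case, the ancestors of $v_\sigma$ whose level is a multiple of $k$ have depth $>R^+$, so all its ancestors have depth $>R+5\kappa$. By (G3), every vertex of $\sigma$ is visible from $y$, and $\omega_y(\sigma)=0$ as well.
\end{proof}

This completes the proof of Theorem~\ref{th:main}.

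\section{Large entropy implies strong positive recurrence}\label{sec:upper}

In this section, $\tM=X$ is a negatively curved symmetric space with volume entropy $h$. We first bound $\dinf$ in terms of the essential spectrum, which gives Corollary~\ref{cor:dim4}. We then prove Theorem~\ref{th:upper} through an isoperimetric inequality at infinity.

\subsection{Essential spectrum and entropy at infinity}

\begin{prop}\label{prop:spectrum}
Let $h/2<s\le h$. If $\less(M)>s(h-s)$, then $\dinf\le s$.
\end{prop}

\begin{proof}
For $\ell\ge1$, let $S$ be the operator on $L^2(M)$ which integrates the lift of a function over balls of radius $\ell+2$ in $X$. It equals $\psi(\Delta)$, where $\psi(\nu)$ is the integral over such a ball of the spherical function $\Phi_\nu$ of eigenvalue $\nu$. For $\nu\ge s(h-s)$, we have $|\Phi_\nu(t)|\le\Phi_{s(h-s)}(t)\le Ce^{(s-h)t}$, see~\cite[Chapter IV]{Hel}. Hence $|\psi(\nu)|\le C_0e^{s\ell}$ for these $\nu$, with $C_0$ independent of $\ell$.

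The spectral projection of $\Delta$ on $[0,s(h-s)]$ has finite rank. Therefore, if $\chi$ is the indicator function of the complement of a large enough compact set $K\subset M$, then $\|\chi S\chi\|\le2C_0e^{s\ell}$.

Let $B$ be a closed ball of radius $R$ about $o$ whose projection contains the $2$-neighborhood of $K$. Let $u\in L^2(M)$ be the sum over $\Gamma$ of the translates of the indicator function of $B(o,R+1)$. Unfolding the integrals, we see that $\langle u,(\chi S\chi)^nu\rangle$ is the sum over $\gamma\in\Gamma$ of the volume of the set of $(x_0,\dots,x_n)\in X^{n+1}$ such that
\[
x_0\in B(o,R+1)\,,\quad x_n\in B(\gamma o,R+1)\,,\quad d(x_i,x_{i+1})\le\ell+2\,,\quad p_\Gamma(x_i)\notin K\,.
\]
Let $\gamma\in\Gamma_B$ satisfy $2R<d(o,\gamma o)\le n\ell-2R$. Place $n+1$ equally spaced points on a corresponding excursion, including its endpoints. The product of the unit balls around them lies in the above set. If $v$ is the volume of a unit ball, the number of such $\gamma$ is thus at most $v^{-n-1}\|u\|^2(2C_0e^{s\ell})^n$. We get
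\[
\dinf\le\delta_{\Gamma_B}\le s+\frac{\log(2C_0/v)}{\ell}\,,
\]
and we let $\ell$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim4}]
Here $h=3$. If $M$ is geometrically finite, then $\less(M)\ge9/4$ by~\cite{LP,Ham}. If $\less(M)>2$, then Proposition~\ref{prop:spectrum} applies with some $s<2$, so that $\dinf<2$. Theorem~\ref{th:main} gives the remaining implication.
\end{proof}

\subsection{An isoperimetric inequality at infinity}

Assume now that $\dim X=2m$ and that $\Gamma$ is of type $FP_m$. For $F\subset M$, let $\partial_2F$ be the set of points $x$ such that the closed ball of radius $2$ about $x$ meets both $F$ and its complement.

\begin{prop}\label{prop:iso}
There exist $C>0$, depending only on $X$, and a compact set $K\subset M$, such that $\vol(F)\le C\vol(\partial_2F)$ for every bounded open set $F\subset M\setminus K$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
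Let $u\ge0$ be a smooth function on $M$, with compact support outside the $2$-neighborhood of $K$. Let $\bar u$ be obtained by averaging its lift $\tilde u$ over unit balls. Then $\int_M\bar u=\int_Mu$. By the Poincaré inequality, the oscillation of $\bar u$ on $B(x,2)\subset X$ is at most $C\int_{B(x,3)}|\nabla\tilde u|$. Apply Proposition~\ref{prop:iso} to the sets $\{\bar u>t\}$ and integrate over $t>0$. Fubini's theorem gives
\[
\int_Mu\le C'\int_M|\nabla u|\,,
\]
with $C'$ depending only on $X$. Taking $u=f^2$, we get $\|f\|_2\le2C'\|\nabla f\|_2$ for every smooth compactly supported $f$ vanishing on a fixed compact set. By the decomposition principle~\cite{DL}, $\less(M)\ge1/(2C')^2$. We conclude by applying Proposition~\ref{prop:spectrum} to $s=h-\varepsilon$, with $\varepsilon$ small in terms of $C'$ and $h$.
\end{proof}

Proposition~\ref{prop:iso} will follow from the truncation argument of Cheeger and Gromov~\cite{ChGr}. In order to ignore the thin part of $M$, we apply it to a random triangulation, in the spirit of~\cite{Gab}.

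Let $G=\Isom(X)$. Fix a torsion-free cocompact lattice $\Gamma_0<G$ and a $\Gamma_0$-invariant triangulation $\Sigma$ of $X$, whose simplices have diameter at most $1$. Choose equivariantly a point in each simplex, its {\em center}. The space $\Omega=G/\Gamma_0$ carries a $G$-invariant probability measure. For $\theta=g\Gamma_0\in\Omega$, set $\Sigma_\theta=g\Sigma$. Let $N_t$ denote the open $t$-neighborhood of $\Gamma o$.

\begin{lemm}\label{lem:push}
There is $t_0$ such that, for all $t$ and $\theta$, every $\ell^2$ $m$-cycle of $\Sigma_\theta$ supported in $N_t$ is the sum of an $\ell^2$ chain supported in $N_{t_0}$ and the boundary of an $\ell^2$ chain.
\end{lemm}

\begin{proof}
As $\Gamma$ is of type $FP_m$, Brown's criterion~\cite[Theorem 2.2]{Brown} shows that for every $a$ there is $a'$ such that $N_a\subset N_{a'}$ induces the zero map on reduced homology in degrees $<m$.

This property has the following uniform version. For every $a$, there is $a'$ such that, for every $e$, each reduced real cycle of $\Sigma_\theta$ of degree $<m$ supported in $N_a\cap B(x,e)$ bounds a chain of $\Sigma_\theta$ in $N_{a'}\cap B(x,e')$. The radius $e'$ and the ratio of the norms are bounded in terms of $a$ and $e$. Indeed, up to the action of $\Gamma$, all these cycles lie in one compact polyhedron contained in $N_{a+1}$. Its homology is finite-dimensional, so it dies in a compact subset of the neighborhood that Brown's criterion associates with $a+1$. Passing to simplicial chains enlarges supports by at most $1$. The bound on norms holds because $\Sigma$ has finitely many subcomplexes of bounded diameter modulo $\Gamma_0$.

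We now define a chain map $Q$ on the simplices of dimension $\le m$ contained in $N_t$. It sends a vertex to a vertex within $1$ of a nearest point of $\Gamma o$. Inductively, $Q\sigma$ is a filling of $Q\partial\sigma$ as above. The image of $Q$ is supported in some $N_{t_0}$, with $t_0$ independent of $t$ and $\theta$. The norm of $Q\sigma$, and the distance from $\sigma$ to each point of its support, are bounded in terms of $t$.

Since balls are contractible, the same induction provides a chain homotopy $\Psi$ with $\partial\Psi+\Psi\partial=\mathrm{Id}-Q$, satisfying bounds of the same kind. Both operators are therefore bounded on $\ell^2$, and an $\ell^2$ cycle $\xi$ equals $Q\xi+\partial\Psi\xi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Let $K$ be the closure of $p_\Gamma(N_{t_0})$. An $\ell^2$ $m$-chain of $\Sigma_\theta$ is {\em harmonic} if it is both a cycle and a cocycle. Let $\Pi_\theta$ be the orthogonal projection on harmonic chains. It is nonzero, because the middle $L^2$-Betti number of a closed negatively curved locally symmetric manifold of even dimension is positive~\cite{Borel}, see also~\cite[Theorem 5.12]{Luck}.

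For a Borel set $E\subset X$, let $\Sigma_\theta(E)$ be the set of $m$-simplices with center in $E$. By $G$-invariance, there are $c_1,c_2>0$, depending only on $X$ and $\Sigma$, such that
\begin{equation}\label{eq:density}
\int_\Omega\sum_{\sigma\in\Sigma_\theta(E)}\|\Pi_\theta\sigma\|^2\,d\theta=c_1\vol(E)\,,\qquad\int_\Omega\#\Sigma_\theta(E)\,d\theta=c_2\vol(E)\,.
\end{equation}

Set $I_\theta=\Sigma_\theta(p_\Gamma^{-1}F)$ and $J_\theta=\Sigma_\theta(p_\Gamma^{-1}\partial_2F)$. We claim that a harmonic chain $\xi$ which vanishes on $J_\theta$ also vanishes on $I_\theta$. Consider the $m$-simplices incident to a given simplex of dimension $m\pm1$. Their centers are at mutual distance at most $2$. Hence they are all in $I_\theta$, or all outside $I_\theta$, or all in $J_\theta$. The restriction $\xi'$ of $\xi$ to $I_\theta$ is therefore harmonic. By Lemma~\ref{lem:push}, $\xi'=\xi''+\partial\xi'''$, with $\xi''$ supported in $N_{t_0}$. Now $\xi'$ is orthogonal to $\xi''$ because $F\cap K=\emptyset$, and to $\partial\xi'''$ because it is a cocycle. Thus $\xi'=0$.

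Let $V_\theta$ be the closed span of the $\Pi_\theta\tau$, for $\tau\in J_\theta$. The claim means that $\Pi_\theta\sigma\in V_\theta$ for $\sigma\in I_\theta$. For such $\sigma$, the vector $\Pi_\theta\sigma$ is then the orthogonal projection of $\sigma$ on $V_\theta$. Let $U_\theta:\ell^2(J_\theta)\to V_\theta$ be the partial isometry in the polar decomposition of the restriction of $\Pi_\theta$ to $\ell^2(J_\theta)$. It is onto, so that
\[
\sum_{\tau\in J_\theta}\langle U_\theta\tau,\sigma\rangle^2=\|\Pi_\theta\sigma\|^2\quad(\sigma\in I_\theta)\,,\qquad\sum_{\sigma\in I_\theta}\langle U_\theta\tau,\sigma\rangle^2\le1\quad(\tau\in J_\theta)\,.
\]
The function $(\theta,\sigma,\tau)\mapsto\langle U_\theta\tau,\sigma\rangle^2$ is measurable and $\Gamma$-invariant, and $\Gamma$ preserves the measure on $\Omega$. We may thus integrate it modulo $\Gamma$ by placing either the center of $\sigma$ or the center of $\tau$ in a fundamental domain. With~\eqref{eq:density}, this gives $c_1\vol(F)\le c_2\vol(\partial_2F)$.
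\end{proof}

\end{document}
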